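\documentclass{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{claim}{Claim}[thm]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{fact}[thm]{Fact}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thma}{Theorem~A}
\newtheorem*{thmat}{Theorem~A$'$}
\newtheorem*{thmb}{Theorem~B}
\newtheorem*{thmc}{Theorem~C}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{setup}[thm]{Setup}
\newtheorem*{q}{Question}

\DeclareMathOperator{\otp}{otp}
\DeclareMathOperator{\cf}{cf}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\fs}{FS}
\DeclareMathOperator{\alt}{alt}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\supp}{supp}
\newcommand\sq{\sqsubseteq}
\newcommand\br{\blacktriangleright}
\newcommand\s{\subseteq}
\newcommand\zfc{\textsf{\textup{ZFC}}}
\newcommand\gch{\textsf{\textup{GCH}}}

\title{Sums of $n+1$ elements in Abelian groups of size $\aleph_n$}
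\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove in $\zfc$ that, for every positive integer $n$, every Abelian group of size $\aleph_n$ can be colored by natural numbers so that every uncountable set has $n+1$ distinct elements whose sum has any prescribed color. For $n=2$, this removes the failure of the continuum hypothesis from a theorem of Feldman and Rinot. The number $n+1$ is optimal. As a corollary, $\omega_n\nrightarrow[\omega_1]^{n+1}_\omega$ holds for every $n$; in $\zfc$, this was known for $n\le3$.
\end{abstract}
\maketitle

\section{Introduction}

Hindman's theorem finds, for any finite coloring of an infinite Abelian group, an infinite set all of whose finite sums have the same color. If the set is required to be uncountable, then the statement fails, and one may ask how short the sums witnessing the failure can be. For a subset $X$ of an Abelian group $G$, let $\fs_n(X)$ be the set of sums of $n$ distinct elements of $X$. As in \cite{FR}, we write $G\nrightarrow[\omega_1]^{\fs_n}_\omega$ if some $c:G\rightarrow\omega$ maps $\fs_n(X)$ onto $\omega$ for every uncountable $X\s G$. This implies the classical relation $|G|\nrightarrow[\omega_1]^n_\omega$. The following results are the closest to ours.
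\begin{enumerate}
\item Fern\'andez-Bret\'on and Rinot \cite{FBR} colored every Abelian group so that the finite sums from any uncountable set attain all of $\omega$ many colors, with no bound on the length of the sums. If $|G|=\aleph_1$, then they obtained $G\nrightarrow[\omega_1]^{\fs_2}_\omega$.
\item Feldman and Rinot \cite{FR} proved that $G\nrightarrow[\omega_1]^{\fs_3}_\omega$ for $|G|=\aleph_2$, assuming $2^{\aleph_0}>\aleph_1$. They also showed that the extraction principle for pairs underlying their method fails under the continuum hypothesis.
\item The relation $\omega_n\nrightarrow[\omega_1]^{n+1}_\omega$ was proved in $\zfc$ by Todor\v{c}evi\'c for $n=1$ \cite{T87} and $n=2$ \cite{T94}, and recently by Todor\v{c}evi\'c and Zhang \cite{TZ2} for $n=3$. For all $n$, it holds in $L$ by a theorem of Shore \cite{Sh}. See \cite{Be,TZ2} for the history of the general problem.
\end{enumerate}
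These results point to a single statement.

\begin{q} Is it provable in $\zfc$ that $G\nrightarrow[\omega_1]^{\fs_{n+1}}_\omega$ for every positive integer $n$ and every Abelian group $G$ of size $\aleph_n$?
\end{q}

We show that it is.

\begin{thma} Let $n$ be a positive integer and $G$ an Abelian group of size at most $\aleph_n$. There is a coloring $c:G\rightarrow\omega$ such that, for every uncountable $X\s G$ and every $k<\omega$, there are distinct $x_0,\ldots,x_n\in X$ with $c(x_0+\cdots+x_n)=k$.
\end{thma}

Passing to supports, as in \cite{FBR}, reduces this to a statement about unions.

\begin{thmat} For every positive integer $n$, there is $d:[\omega_n]^{<\omega}\rightarrow\omega$ such that, for every uncountable $\mathcal X\s[\omega_n]^{<\omega}$ and every $k<\omega$, there are distinct $x_0,\ldots,x_n\in\mathcal X$ with $d(x_0\cup\cdots\cup x_n)=k$.
\end{thmat}

Families of singletons then settle the problem in (3).

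\begin{thmb} $\omega_n\nrightarrow[\omega_1]^{n+1}_\omega$ holds for every positive integer $n$.
\end{thmb}

Neither the number of summands nor the size of the group can be improved in $\zfc$.

\begin{thmc} Assume $\gch$. For an uncountable Abelian group $G$ and a positive integer $n$, $G\nrightarrow[\omega_1]^{\fs_n}_\omega$ holds iff $|G|<\aleph_n$.
\end{thmc}

Also, Chang's conjecture forbids $\omega_1$ colors once $|G|\ge\aleph_2$. We do not treat the non-Abelian magmas or the sets $X$ of larger prescribed size that are also considered in \cite{FR}.

The proof combines several known ideas. The iterated injections of Section~\ref{hulls} are those of Kuratowski's free set theorem \cite{Ku}. Recovering a limit ordinal as the least element of a finite set above a given point is the idea of the square-bracket operation \cite{T87}. The oscillation arguments are variations on those of \cite{T94,T07}, and comparing order-types in order to discard an initial segment is adapted from \cite{TZ1}. Moore's rectangular coloring \cite{Mo} is used as a black box; it appears in \cite{TZ2} as well. Descending from $\omega_m$ to $\omega_{m-1}$ along splitting levels goes back to \cite{EHR}.

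To these we add two devices. First, we pass to an uncountable set all of whose uncountable subsets have the same Skolem hull. A generic tuple from this set then generates any given element of the hull, and an ordinal that has been recovered can replace a member of the tuple in recovering a second ordinal. Second, we do not isolate the summands inside a union. Instead we add up one color for each $m\le n$, and arrange that all terms but one stay constant while the remaining term runs through a long interval.

\subsection{Organization of this paper}
Section~\ref{pre} fixes notation. Section~\ref{hulls} studies hulls and generic tuples, and Section~\ref{oscsec} contains two oscillation lemmas. In Section~\ref{fans}, we color $(m+1)$-tuples from $\omega_m$ so that many colors appear on every configuration of a certain kind, called a fan. In Section~\ref{finite}, we pass from fans to arbitrary families of finite sets. The theorems above are derived in Section~\ref{dots}.

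\section{Preliminaries}\label{pre}

A \emph{model} is a countable elementary submodel $M$ of $H_\chi$, for a large regular $\chi$, containing the objects under discussion. Its \emph{height} is $M\cap\omega_1$. A \emph{node} is a transfinite binary sequence, and $r\sq s$ means that $s$ extends $r$. For incomparable nodes, $\Delta(r,s)$ is the first place where they differ.

\begin{fact}[Moore, \cite{Mo}]\label{moore} There is $h:\omega_1\times\omega_1\rightarrow\omega$ such that, for all uncountable $A,B\s\omega_1$ and $k<\omega$, there are $\alpha\in A$ and $\beta\in B$ with $\alpha<\beta$ and $h(\alpha,\beta)=k$.
\end{fact}

\begin{setup} Until the end of Section~\ref{fans}, $m$ is a positive integer and $\mathfrak H:=(H_{\omega_{m+1}},\in,\lhd)$, where $\lhd$ is a well-ordering. Each of the following is chosen $\lhd$-least:
\begin{itemize}
\item an injection $\alpha\mapsto b_\alpha$ from $\omega_m$ to ${}^{\omega_{m-1}}2$; we write $\Delta(\alpha,\beta)$ for $\Delta(b_\alpha,b_\beta)$;
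\item for $1\le i\le m$ and $\gamma<\omega_i$, an injection $e^i_\gamma:\gamma\rightarrow\omega_{i-1}$;
\item for $0<\gamma<\omega_m$, a closed cofinal $C_\gamma\s\gamma$ of order-type $\cf(\gamma)$.
\end{itemize}
\end{setup}

\subsection{Walks on ordinals}
The \emph{walk} from $\beta$ to $\alpha\le\beta$ starts at $\beta$ and steps from $\gamma$ to $\min(C_\gamma\setminus\alpha)$ until it reaches $\alpha$. Put $\Sigma(\alpha,\alpha):=\emptyset$, and for $\alpha<\beta$ put
$$\Sigma(\alpha,\beta):=(C_\beta\setminus\alpha)\cup\Sigma(\alpha,\min(C_\beta\setminus\alpha)).$$

\begin{fact}\label{walk} For every nonzero limit $\xi\le\beta<\omega_m$, there are $\lambda<\xi$ and $\eth\ge\xi$ such that $D:=C_\eth\cap\xi$ is cofinal in $\xi$ and, for all $\alpha\in[\lambda,\xi)$, $\eth$ lies on the walk from $\beta$ to $\alpha$ and
$$\Sigma(\alpha,\beta)\cap\xi=(D\setminus\alpha)\cup\Sigma(\alpha,\min(D\setminus\alpha)).$$
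\end{fact}
\begin{proof} Let $\eth$ be the first ordinal on the walk from $\beta$ to $\xi$ with $\sup(C_\eth\cap\xi)=\xi$. Take $\lambda<\xi$ above $C_\gamma\cap\xi$ for the finitely many $\gamma$ visited before $\eth$.
\end{proof}

\section{Hulls and generic tuples}\label{hulls}

\begin{defn} Let $\langle\tau_j\mid j<\omega\rangle$ list the functions from finite powers of $\omega_m$ to $\omega_m$ that are definable in $\mathfrak H$ without parameters, with $\tau_0$ the identity. For $a\s\omega_m$:
\begin{itemize}
\item $N_k(a)$ is the set of values of the $\tau_j$, $j<k$, on tuples from $a$;
\item $N(a):=\bigcup_{k<\omega}N_k(a)$, and $H_i(a):=N(a\cup\omega_i)$ for $0\le i\le m$.
\end{itemize}
For finite $v$, let $K(v)$ be the least $k\ge1$ such that $v\cap N(a)\s N_k(a)$ for all $a\s v$. Put
$$F(v):=H_{-1}(v):=N_{K(v)}(N_{K(v)}(v)).$$
\end{defn}

Note that $H_0(a)=N(a)$ and $H_m(\emptyset)=\omega_m$. The set $F(v)$ is finite, increases with $v$, and lies between $N_{K(v)}(v)$ and $N(v)$. For finite $a$, the size of $N_k(a)$ is bounded in terms of $k$ and $|a|$.

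\begin{lemma}\label{total} Suppose that $a\s\omega_m$ is finite and $0\le i\le m$.
\begin{enumerate}
\item If $i\ge1$, then for every $y\in H_i(a)$ there is $\zeta_y\in N(a\cup\{y\})\cap\omega_i$ with $y\in N(a\cup\{\zeta_y\})$.
\item Every finite nonempty $b\s H_i(a)$ has an element $y$ with $b\s H_{i-1}(a\cup\{y\})$. If $i=0$, then moreover $b\s N_{K(a\cup\{y\})}(a)$.
\end{enumerate}
\end{lemma}
\begin{proof} (1) Coding tuples by single ordinals, write $y=\tau_j(\bar\alpha,\zeta)$ with $\bar\alpha$ from $a$ and $\zeta<\omega_i$. Let $\zeta_y$ be the least such $\zeta$ for this $j$ and $\bar\alpha$.

(2) If $i\ge1$, take $y$ with $\zeta_y$ largest, and note that $\zeta_y\s H_{i-1}(\{\zeta_y\})$ by way of $e^i_{\zeta_y}$. If $i=0$, take $y$ maximizing the least $k$ with $y\in N_k(a)$.
\end{proof}

\begin{cor}\label{score} For every infinite $\Lambda\s\omega_{m-1}$, $\{|F(v)|\mid v\in[\Lambda]^m\}$ is unbounded.
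\end{cor}
\begin{proof} A finite nonempty $b\s\Lambda$ lies in $H_{m-1}(\emptyset)$. Applying Lemma~\ref{total}(2) $m$ times gives $v\s b$ with $|v|\le m$ and $b\s F(v)$.
\end{proof}

The next lemma rests on the well-known fact that a hull is determined by its suprema (cf.~\cite{Ba}).

\begin{lemma}\label{stable} Every nonempty family $\mathcal F$ of subsets of $\omega_m$ has a member $A$ such that $N(B)=N(A)$ whenever $B\in\mathcal F$ and $B\s A$.
\end{lemma}
\begin{proof} Choose $A$ for which $\langle\sup(N(A)\cap\omega_i)\mid1\le i\le m\rangle$ is lexicographically least. Then $B$ gives the same sequence. We show $N(A)\cap\omega_i\s N(B)$ by induction on $i$, the case $i=0$ being trivial. Given $\beta\in N(A)\cap\omega_i$, pick $\gamma\in N(B)\cap\omega_i$ above $\beta$. Then $e^i_\gamma(\beta)\in N(A)\cap\omega_{i-1}\s N(B)$, so $\beta\in N(B)$.
\end{proof}

\begin{defn} A set $X\s\omega_m$ of order-type $\omega_1$ is \emph{stable} if $N(A)=N(X)$ for all uncountable $A\s X$. For such an $X$, we write $N:=N(X)$ and $\theta_i:=\sup(N\cap\omega_i)$. The \emph{depth} of $X$ is the largest $i$ with $1\le i<m$ and $\cf(\theta_i)=\omega$, and is $0$ if there is no such $i$.
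\end{defn}

By Lemma~\ref{stable}, every uncountable subset of $\omega_m$ has a stable subset. (This notion of stability is unrelated to the one in \cite{T07,FR}.)

\begin{lemma}\label{cover} If $X$ is stable of depth $i$, then for every countable $Y\s N$ there is a finite $a\s N$ with $Y\s H_i(a)$.
\end{lemma}
\begin{proof} For a large enough $p\in X$, $Y\s N(X\cap p)\s H_{m-1}(\{p\})$. Suppose that $Y\s H_j(a)$, where $i<j<m$ and $a\s N$ is finite. As $\cf(\theta_j)=\omega_1$, some $\zeta\in N\cap\omega_j$ bounds the ordinals $\zeta_y$, $y\in Y$. Then $Y\s H_{j-1}(a\cup\{\zeta\})$.
\end{proof}

\subsection{Drawing from ultrafilters}
Fix a stable $X$. We shall draw finitely many variables one after the other, each from an ultrafilter that may depend on the values already drawn. A statement holds \emph{almost surely} (a.s.) if it is true for almost all values of the first variable, for almost all values of the second, and so on. This defines an ultrafilter on the set of outcomes. A \emph{random set} is a finite subset of $\omega_m$, of bounded size, determined by the variables.

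\begin{defn} Let $a$ be a random set, $q$ a variable with values in $N$, and $N'\s N$.
\begin{itemize}
\item $a$ is \emph{$i$-covering for $N'$} if each fixed $\eta\in N'$ is a.s.\ in $H_i(a)$.
\item $q$ \emph{precedes} $a$ if $q$ is drawn from a fixed ultrafilter, and $a$ is determined by a set of later variables whose ultrafilters depend only on variables in this same set.
\item $q$ \emph{generates} $N'$ if its ultrafilter is nonprincipal and $N'\s N(A)$ for every member $A$ of it.
\end{itemize}
\end{defn}

If $q$ precedes $a$ and $a$ is $i$-covering for $N$, then a.s.\ $q\in H_i(a)$. By stability, a variable drawn from a uniform ultrafilter on an uncountable subset of $X$ generates $N$.

\begin{lemma}\label{step} Suppose that $0\le i\le m$, that $q$ precedes $a$ and generates $N'$, and that a.s.\ $q\in H_i(a)$. Then $a\cup\{q\}$ is $(i-1)$-covering for $N'$.
\end{lemma}
\begin{proof} Suppose that this fails for $\eta\in N'$. Then the ultrafilter of $q$ contains the set $A$ of those $y$ for which a.s.\ $y\in H_i(a)$ and $\eta\notin H_{i-1}(a\cup\{y\})$. Pick a finite $b\s A$ and $j<\omega$ with $\eta\in N_j(b)$. Enlarge $b$ within $A$ so that it is larger than every possible $N_j(a)$. As $b$ is finite, a single value of $a$ works for all $y\in b$. Let $y\in b$ be given by Lemma~\ref{total}(2).

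$\br$ If $i\ge1$, then $\eta\in N(b)\s H_{i-1}(a\cup\{y\})$.

$\br$ If $i=0$, then $b\s N_k(a)$ for $k:=K(a\cup\{y\})$. So $k>j$, and $\eta\in N_j(b)\s F(a\cup\{y\})$.

Either way, we have contradicted $y\in A$.
\end{proof}

\begin{cor}\label{generic} Let $r\le m$, and draw $p_r,\ldots,p_1$, in this order, from fixed uniform ultrafilters on uncountable subsets of $X$. Then $\{p_1,\ldots,p_r\}$ is $(m-r)$-covering for $N$, and a.s.\ $p_r<\cdots<p_1$.\qed
\end{cor}

The next lemma says that one more variable, of any kind, gains one more step.

\begin{lemma}\label{late} Let $r<m$. Suppose that $a$ is $r$-covering for $N$, and that $y$ is a random ordinal with $y\in H_r(a)$ a.s. Suppose that $q_1,\ldots,q_r$ are drawn in this order and precede $a\cup\{y\}$, that $q_1$ generates $N'$, and that $q_2,\ldots,q_r$ generate $N$. Put $w:=a\cup\{q_1,\ldots,q_r\}$. Then:
\begin{enumerate}
\item $w$ is $0$-covering for $N'$;
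\item either a.s.\ $y\in N(w)$, or $w\cup\{y\}$ is $(-1)$-covering for $N'$;
\item if $y$ is drawn after $w$ from a nonprincipal ultrafilter, then $w\cup\{y\}$ is $(-1)$-covering for $N'$.
\end{enumerate}
\end{lemma}
\begin{proof} Put $a_j:=a\cup\{q_{j+1},\ldots,q_r\}$. By Lemma~\ref{step}, $a_j$ is $j$-covering for $N$ when $j\ge1$, and (1) holds.

(2) If the first alternative fails, pick $j\ge1$ such that a.s.\ $y\in H_j(a_j)$ and $y\notin H_{j-1}(a_j\cup\{q_j\})$. Lemma~\ref{total}(2), applied to $\{y,q_j\}$, shows that a.s.\ $q_j\in H_{j-1}(a_j\cup\{y\})$. Now apply Lemma~\ref{step} to $q_j,q_{j-1},\ldots,q_1$ in turn, starting from $a_j\cup\{y\}$. These $j$ applications bring the index from $j-1$ down to $-1$.

(3) By (2), we may assume that a.s.\ $y\in N(w)$. Let $\eta\in N'$. By (1), a.s.\ $\eta\in N_k(w)$ for some $k$ determined before $y$ is drawn. As $N_k(w)$ is finite, a.s.\ $y\notin N_k(w)$. So $K(w\cup\{y\})>k$ and $\eta\in F(w\cup\{y\})$.
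\end{proof}

\section{Oscillation}\label{oscsec}

\begin{setup} In this section $X$ is stable and $\delta:=\sup(X)$. For a nonzero limit $t<\omega_1$, let $\xi_t$ be the supremum of the first $t$ elements of $X$, and let $\eta_t:=\min(N\setminus\xi_t)$. Stationary sets and clubs consist of such $t$. Note that $\sup(M\cap\delta)=\xi_t$ for a model $M$ of height $t$.
\end{setup}

\begin{defn} Let $S$ be stationary. A sequence $\langle D_t\mid t\in S\rangle$, with $D_t$ a cofinal subset of $\xi_t$, is \emph{thin} if for every club $E$ and all large enough $t\in S$, there is $s\in E\cap t$ with $\sup(D_t\cap\xi_s)<\xi_s$.

For such a sequence, a \emph{state} is a pair $(T,\beta)$ with $T\s S$ and $\beta<\delta$ such that $\{t\in T\mid D_t\cap[\beta,\gamma)=\emptyset\}$ is stationary for every $\gamma<\delta$.
\end{defn}

\begin{lemma}\label{move} Suppose that $\langle D_t\mid t\in S\rangle$ is thin.
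\begin{enumerate}
\item For every stationary $T\s S$, $(T,\beta)$ is a state for all large enough $\beta<\delta$.
\item Let $M$ be a model of height $s$, let $(T,\beta)\in M$ be a state, and let $\mu<\xi_s$. Let $\phi\in M$ satisfy $\phi(t)<\xi_t$ for all $t\in T$. Then there is a state $(T',\beta')\in M$ with $T'\s T$ such that, for all $t\in T'$, $\phi(t)<\beta'$ and $D_t\cap[\beta,\beta')$ is a nonempty subset of $(\mu,\beta')$.
\end{enumerate}
\end{lemma}
\begin{proof} (1) It suffices to find one $\beta$. If there is none, then for every $a<\omega_1$ there are $g(a)<\omega_1$ and a club $E_a$ such that $D_t$ meets $[\xi_a,\xi_{g(a)})$ for all $t\in T\cap E_a$. Let $E$ be the club of limits of limits that are closed under $g$ and lie in the diagonal intersection of the $E_a$. For $s<t$ in $E$ with $t\in T$, $D_t$ is unbounded in $\xi_s$. This contradicts thinness.

(2) Work in $M$. Pick $\gamma<\delta$ above $\mu$ and $\beta$. On the stationary set of $t\in T$ with $\xi_t>\gamma$ and $D_t\cap[\beta,\gamma)=\emptyset$, use Fodor's lemma to bound $\phi(t)$ and $\min(D_t\setminus\gamma)$. Then apply (1).
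\end{proof}

\begin{defn} Let $\eta'<\eta<\omega_m$. For $\gamma\in C_\eta\cap\eta'$, write $\pi(\gamma):=\otp(C_\eta\cap\gamma)$ and $\pi'(\gamma):=\otp(C_{\eta'}\cap\gamma)$. Let $\osc(\eta',\eta)$ be the number of values of $\pi'$ that exceed $\sup\{\pi'(\gamma)\mid\pi(\gamma)<\pi'(\gamma)\}$, if this number is finite, and $0$ otherwise.
\end{defn}

\begin{lemma}\label{osclemma} For every club $E$, there are $t'\in E$ and stationary sets $T_l\s E\setminus(t'+1)$, $l<\omega$, such that:
\begin{enumerate}
\item $\osc(\eta_{t'},\eta_t)=l$ for all $t\in T_l$;
\item $\eta_{t'}\in N(\{\eta_t\mid t\in T\})$ for every stationary $T\s T_l$.
\end{enumerate}
\end{lemma}
\begin{proof} Each $\eta_t$ is a limit ordinal. Choose a stationary $S\s E$ on which $\cf(\eta_t)$ has a constant value $\kappa$. By Lemma~\ref{stable}, we may assume that $N(\{\eta_t\mid t\in T\})$ is the same for all stationary $T\s S$. Then (2) holds whenever $t'\in S$ and $T_l\s S$.

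Put $D_t:=C_{\eta_t}\cap\xi_t$ and $\theta:=\sup(N\cap\kappa)$. Since $\eta_t\in N$, and $N\cap\eta_t$ is a cofinal subset of $\xi_t$, the set $D_t$ is cofinal in $\xi_t$ and has order-type $\theta$. In particular, $\cf(\theta)=\omega$.

If $s<t$ are in $S$, then $D_t$ is bounded in $\xi_s$. Otherwise, $\sup(C_{\eta_t}\cap\eta_s)$ belongs to $N\cap[\xi_s,\eta_s]$ and so equals $\eta_s$, giving $\cf(\eta_s)\le\otp(C_{\eta_t}\cap\eta_s)<\kappa$. Thus $\langle D_t\mid t\in S\rangle$ is thin.

Fix a state $(S,\beta)$. As $\cf(\theta)=\omega$ and $\cf(\delta)=\omega_1$, there is $\zeta_0<\theta$ such that $(T,\beta)$ is a state for $T:=\{t\in S\mid\otp(D_t\cap\beta)\le\zeta_0\}$. Take a continuous chain of models containing all of the above, and pick $t'\in S$ that is a limit of heights lying in $S$.

Given $l$, pick models $M_0\s\cdots\s M_l$ from the chain, with heights $s_0<\cdots<s_l$ in $S\cap t'$, so that the ordinals $g_r:=\otp(D_{t'}\cap\xi_{s_r})$ satisfy $\zeta_0<g_0<\cdots<g_l$. Put $Q_r:=(\sup(D_{t'}\cap\xi_{s_r}),\xi_{s_r})$, and pick $\zeta_1\in M_0$ with $g_l<\zeta_1<\theta$. Starting from $(T,\beta)$, apply Lemma~\ref{move}(2) in $M_0,\ldots,M_l$ in turn, with $\mu$ the left endpoint of $Q_r$. In the first application, let $\phi(t)$ be the $\zeta_1^{\text{th}}$ element of $D_t$. The last state yields a stationary $T_l\s T\setminus(t'+1)$ such that, for every $t\in T_l$:
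\begin{itemize}
\item $D_t\cap[\beta,\eta_{t'})$ is contained in $Q_0\cup\cdots\cup Q_l$ and meets each $Q_r$;
\item $\otp(D_t\cap\xi_{s_0})>\zeta_1$.
\end{itemize}
Consider the pair $(\eta_{t'},\eta_t)$. We have $\pi'\le g_0$ below $\beta$, and $\pi'=g_r$ on $Q_r$. At the first point of $D_t\cap Q_0$ we have $\pi\le\zeta_0<\pi'$, whereas $\pi>\zeta_1>\pi'$ on $Q_1\cup\cdots\cup Q_l$. So the values counted by $\osc$ are exactly $g_1,\ldots,g_l$.
\end{proof}

The second lemma is needed only for $m=2$. It is a three-set form of the oscillation argument of \cite{T94}.

\begin{defn} For $\alpha_0<\alpha_1<\alpha_2<\omega_2$, let $\epsilon_0:=\omega_2$,
$$\epsilon_{2j+1}:=\sup(\Sigma(\alpha_0,\alpha_1)\cap\epsilon_{2j}),\qquad\epsilon_{2j+2}:=\sup(\Sigma(\alpha_0,\alpha_2)\cap\epsilon_{2j+1}).$$
Let $\alt(\alpha_0,\alpha_1,\alpha_2)$ be the least $j$ with $\epsilon_{j+1}=\epsilon_j$.
\end{defn}

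\begin{lemma}\label{altlemma} Suppose that $m=2$, that $X$ has depth $1$, and that $X_0,X_1,X_2\s X$ are uncountable. Then there are $\alpha_0\in X_0$, $\alpha_2\in X_2$ and $k<\omega$ such that, for every $l<\omega$, some $\alpha_1\in X_1\cap(\alpha_0,\alpha_2)$ satisfies $\alt(\alpha_0,\alpha_1,\alpha_2)=k+2l$.
\end{lemma}
\begin{proof} Here $\theta:=N\cap\omega_1$ is a countable ordinal, so $N\cap\gamma$ is countable for all $\gamma<\delta$. If Fact~\ref{walk} is applied to $\xi_t$ and a point of $X$, then $\eth\in N$. Hence $\otp(C_\eth\cap\alpha)<\theta$ for all $\alpha\in X\cap\xi_t$, and $\otp(D)\le\theta$.

Let $\lambda_t$ and $D_t$ be given by Fact~\ref{walk} for $\xi_t$ and $\gamma_t:=\min(X_1\setminus\xi_t)$. Fix $\lambda<\delta$ and a stationary $S$ on which $\lambda_t\le\lambda$. The bound on order-types makes $\langle D_t\mid t\in S\rangle$ thin. Fix a state $(S,\beta)$ and a continuous chain of models containing these objects.

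Pick a height $t'$ such that every final segment of the set of smaller heights has order-type above $\theta$. Pick $\alpha_2\in X_2\setminus\xi_{t'}$, and let $\lambda'$ and $D'$ be given by Fact~\ref{walk} for $\xi_{t'}$ and $\alpha_2$. Pick $\alpha_0\in X_0\cap\xi_{t'}$ above $\lambda,\lambda',\beta$. The set $\Sigma':=\Sigma(\alpha_0,\alpha_2)$ agrees with $D'$ on a final segment of $\xi_{t'}$, and $\otp(D')\le\theta$. So the chain has models $M_r$, $r<\omega$, of increasing heights $s_r<t'$, such that $\alpha_0\in M_0$ and the ordinals $\mu_r:=\sup(\Sigma'\cap\xi_{s_r})$ satisfy
$$\alpha_0<\mu_r<\xi_{s_r}\le\mu_{r+1}.$$
Put $Q_r:=(\mu_r,\xi_{s_r})$.

Apply Lemma~\ref{move}(2) to $(S,\beta)$ in $M_0$, with $\mu:=\mu_0$. On the resulting stationary set, $\min(D_t\setminus\alpha_0)$ lies in a countable subset of $N$. Shrinking this set within $M_0$ and using Lemma~\ref{move}(1), we get a state $(T_0,\beta_0)\in M_0$ and $\epsilon\in Q_0\cap\beta_0$ with $\min(D_t\setminus\alpha_0)=\epsilon$ for all $t\in T_0$.

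Given $l$, apply Lemma~\ref{move}(2) in $M_1,\ldots,M_l$ with $\mu_1,\ldots,\mu_l$, arriving at a state $(T_l,\beta_l)$. Pick $t\in T_l\cap M_{l+1}$ with $\xi_t>\mu_{l+1}$ and $D_t\cap[\beta_l,\mu_{l+1}]=\emptyset$, and let $\alpha_1:=\gamma_t$. Then $\Sigma(\alpha_0,\alpha_1)$ is the union of $\Sigma(\alpha_0,\epsilon)$ and a subset of $Q_0\cup\cdots\cup Q_{l+1}$ that meets each $Q_r$ and is bounded in it. So $\epsilon_2,\epsilon_4,\ldots,\epsilon_{2l+4}$ are $\mu_{l+1},\mu_l,\ldots,\mu_0$, and the sequence decreases strictly up to that point. Its continuation depends only on $\mu_0$, $\Sigma(\alpha_0,\epsilon)$ and $\Sigma'$, none of which depends on $l$.
\end{proof}

\section{Coloring fans}\label{fans}

\begin{defn} A \emph{fan} in $X\s\omega_m$ consists of an uncountable $P\s X$, a countable family $\mathcal A$ of uncountable subsets of $X$, a countable set $\Lambda\s\omega_{m-1}$, and sequences $\langle(A_k(p),\nu_k(p))\mid k<\omega\rangle$ in $\mathcal A\times\Lambda$, for $p\in P$, such that:
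\begin{itemize}
\item $\nu_k(p)$ is strictly increasing in $k$, and $b_p(\nu_k(p))$ does not depend on $k$ or $p$;
\item $p\notin A_k(p)$, and $\Delta(\alpha,p)=\nu_k(p)$ for all $\alpha\in A_k(p)$;
\item for $k<m$, the set $A_k:=A_k(p)$ does not depend on $p$.
\end{itemize}
We may assume that every member of $\Lambda$ has the form $\nu_k(p)$, so that $\Lambda\s N(X)$.

A \emph{configuration} in the fan is a pair $(I,J)$ of finite sets such that, for some $p\in P$ and $k_1<\cdots<k_m$:
\begin{itemize}
\item $J$ is contained in one of the sets $A_{k_r}(p)$, and $I$ consists of $p$ and one point from each of the others;
\item $J$ lies below $\max(I)$, and no point of $I$ lies between two points of $J$;
\item for every $\alpha\in J$, the second largest point of $I\cup\{\alpha\}$ is in $A_{k_1}(p)$.
\end{itemize}
\end{defn}

\begin{defn}\label{cm} Define $c_m:[\omega_m]^{m+1}\rightarrow\omega$ as follows. Given $\alpha_0<\cdots<\alpha_m$, let $\nu:=\Delta(\alpha_0,\alpha_m)$ and, if $m\ge2$, let $\nu':=\Delta(\alpha_1,\alpha_m)$.
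\begin{enumerate}
\item[(I)] If $m=2$ and $b_{\alpha_2}(\nu)\neq b_{\alpha_2}(\nu')$, then the color is $\lfloor\alt(\alpha_0,\alpha_1,\alpha_2)/2\rfloor$.
\item[(II)] If $m\ge3$ and $\nu<\nu'$, then the color is $\osc(\eta',\eta)$, where $w:=\{\alpha_2,\ldots,\alpha_m\}$,
$$\eta:=\min(F(w\cup\{\alpha_0,\nu,\nu'\})\setminus\alpha_1),\qquad\eta':=\min(F(w\cup\{\eta,\nu\})\setminus\alpha_0).$$
\item[(III)] Otherwise, let $w:=\{\alpha_1,\ldots,\alpha_m\}$ and $\beta_0:=\alpha_0$. For $s<m$, let
$$\rho_s:=\min(F(w\cup\{\nu\})\setminus\beta_s),\qquad\beta_{s+1}:=e^{m-s}_{\rho_s}(\beta_s).$$
The color is $h(\otp N(\{\rho_s\mid s<m\}),\otp N(w))$, for $h$ as in Fact~\ref{moore}.
\end{enumerate}
If one of these expressions is undefined, then the color is $0$.
\end{defn}

\begin{thm}\label{core} Every uncountable subset of $\omega_m$ has an uncountable subset $X'$ with the following property. For every fan in $X'$ and every positive integer $L$, there is a configuration $(I,J)$ such that $\{c_m(I\cup\{\alpha\})\mid\alpha\in J\}$ is an interval of $L$ integers.
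\end{thm}
\begin{proof} Pass to a stable subset $X$, and let $i$ be its depth. There are three cases.

\medskip
\underline{\textbf{Case 1: $i>0$ and $m=2$.}} Let $X':=X$. Given a fan, apply Lemma~\ref{altlemma} to $(X_0,X_1,X_2):=(P,A_0,A_1)$. For $p:=\alpha_0$ we have $\nu=\nu_1(p)$ and $\nu'=\nu_0(p)$. The branch $b_{\alpha_2}$ agrees with $b_p$ at $\nu'$ and disagrees with it at $\nu$, so Clause~(I) applies. Take $I:=\{\alpha_0,\alpha_2\}$, and let $J$ consist of the points $\alpha_1$ obtained for $l<L$.

\medskip
\underline{\textbf{Case 2: $i>0$ and $m\ge3$.}} Let $X':=X$, and fix a fan. Since $X$ is stable and $\cf(\theta_i)=\omega$, there is a club $E$ such that, for all $t\in E$, $A\in\mathcal A$ and $\beta<\xi_t$:
\begin{equation}\label{club}
A\cap[\beta,\xi_t)\neq\emptyset\quad\text{and}\quad\sup\bigl(N(A\cap[\beta,\xi_t))\cap\omega_i\bigr)=\theta_i.
\end{equation}
Let $t'$ and the sets $T_l$ be given by Lemma~\ref{osclemma}. Write $\xi':=\xi_{t'}$ and $\eta':=\eta_{t'}$. Fix a nonprincipal ultrafilter $\mathcal W$ on $\omega$ that we use for $k$ and $k'$ below. Draw variables in the following order:
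\begin{enumerate}
\item[(a)] for each $l<L$, $t_l\in T_l$, from an ultrafilter extending the club filter; put $q_l:=\eta_{t_l}$, and note that $q_l$ generates $\{\eta'\}$;
\item[(b)] $p_{m-1},\ldots,p_2,p_1$, from fixed uniform ultrafilters, with $p_j\in A_{j-2}$ for $j\ge2$ and $p_1\in P$; put $w:=\{p_1,\ldots,p_{m-1}\}$ and $a:=\{p_1,\ldots,p_{m-i}\}$;
\item[(c)] $k$, from $\mathcal W$; put $\nu:=\nu_k(p_1)$;
\item[(d)] $x\in A_k(p_1)\cap\xi'$, from an ultrafilter given by the next claim;
\item[(e)] $k'$, from $\mathcal W$; put $\nu':=\nu_{k'}(p_1)$.
\end{enumerate}
By Corollary~\ref{generic}, $a$ is $i$-covering for $N$. By Lemma~\ref{cover}, it follows that a.s.
\begin{equation}\label{all}
(X\cap\xi')\cup\Lambda\s H_i(a).
\end{equation}

\begin{claim} The ultrafilter in \textup{(d)} can be chosen, depending only on $p_1,\ldots,p_{m-i}$ and $k$, so that it contains every final segment of $A_k(p_1)\cap\xi'$, and so that $a\cup\{x\}$ is $(i-1)$-covering for $N$.
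\end{claim}
\begin{proof} Fix values satisfying \eqref{all}. It suffices to find, for every finite $b\s N\cap H_i(a)$ and every $\beta<\xi'$, some $x\in A_k(p_1)\cap[\beta,\xi')$ with $b\s H_{i-1}(a\cup\{x\})$. By Lemma~\ref{total}(1) and \eqref{club}, there is a finite nonempty $b'\s A_k(p_1)\cap[\beta,\xi')$ such that $N(b')\cap\omega_i$ has an element above all $\zeta_y$, $y\in b$. Then $b\s H_{i-1}(a\cup b')$. By \eqref{all} and Lemma~\ref{total}(2), some $x\in b'$ satisfies $b'\s H_{i-1}(a\cup\{x\})$.
\end{proof}

\begin{claim}\label{first} For each $l<L$, a.s.\ $\eta'\in F(w\cup\{q_l,\nu\})$.
\end{claim}
\begin{proof} The set $\{p_1\}$ is $(m-1)$-covering for $N$, and $\nu<\omega_{m-1}$. Apply Lemma~\ref{late}(3) to this set, with $y:=\nu$ and the $m-1$ variables $q_l,p_{m-1},\ldots,p_2$.
\end{proof}

\begin{claim}\label{second} The random set $v:=w\cup\{x,\nu,\nu'\}$ is $(-1)$-covering for $N$.
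\end{claim}
\begin{proof} The $i-1$ variables in $w\setminus a$ generate $N$ and precede $a\cup\{x,\nu,\nu'\}$. They will be the variables $q_1,\ldots,q_r$ of Lemma~\ref{late}.

$\br$ Suppose that a.s.\ $\nu'\in H_{i-1}(a\cup\{x\})$. Apply Lemma~\ref{late}(3) to $a\cup\{x\}$ and $y:=\nu'$.

$\br$ Otherwise, \eqref{all} and Lemma~\ref{total}(2) show that a.s.\ $x\in H_{i-1}(a\cup\{\nu'\})$. So $a\cup\{\nu'\}$ is $(i-1)$-covering for $N$. As $k$ and $k'$ are drawn from the same fixed ultrafilter, the same is true of $a\cup\{\nu\}$. By Lemma~\ref{step}, $w\cup\{\nu\}$ is $0$-covering for $N$.

Apply Lemma~\ref{late}(2) to $a\cup\{\nu'\}$ and $y:=x$. Its second alternative gives the claim, so assume that a.s.\ $x\in N(w\cup\{\nu'\})$. Let $\eta\in N$. Almost surely, $\eta\in N_j(w\cup\{\nu\})$ for some $j$ determined before $x$ is drawn. The size of $N_j(w\cup\{\nu'\})$ is bounded independently of $k'$. Hence only finitely many ordinals belong to this set for $\mathcal W$-almost all $k'$, and so a.s.\ $x\notin N_j(w\cup\{\nu'\})$. Therefore $K(v)>j$ and $\eta\in F(v)$.
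\end{proof}

Each $q_l$ precedes $v$, so a.s.\ $q_l\in F(v)$. We may thus fix an outcome for which $m\le k<k'$, $q_l<p_{m-1}<\cdots<p_1$, and, for all $l<L$,
$$q_l\in F(v),\qquad\eta'\in F(w\cup\{q_l,\nu\}),\qquad F(w\cup\{q_l,\nu\})\cap[x,\xi')=\emptyset.$$
By \eqref{club}, pick $\alpha^l\in A_{k'}(p_1)\cap\xi_{t_l}$ above $\xi'$ and above $F(v)\cap\xi_{t_l}$. Clause~(II) applies to $\{x,\alpha^l\}\cup w$, with the present $\nu$ and $\nu'$. All the finite sets involved lie in $N$, which misses $[\xi_{t_l},q_l)$ and $[\xi',\eta')$. So the clause computes first $q_l$ and then $\eta'$, and the color is $\osc(\eta',q_l)=l$. Take $I:=w\cup\{x\}$ and $J:=\{\alpha^l\mid l<L\}$.

\medskip
\underline{\textbf{Case 3: $i=0$.}} We first attach a tuple of ordinals to every model.

\begin{claim}\label{chain} For every model $M$, there are an uncountable $A_M\s X$ in $M$ and ordinals $\rho^M_0,\ldots,\rho^M_{m-1}\in N$ such that:
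\begin{enumerate}
\item $X\cap M\s N(\{\rho^M_s\mid s<m\})$;
\item if $A\s A_M$ is uncountable, $A\in M$, and $F\s N$ is a finite set containing all the $\rho^M_s$, then there is $\beta_0\in A\cap M$ such that the recursion $\beta_{s+1}:=e^{m-s}_{\rho_s^M}(\beta_s)$ is defined and $\min(F\setminus\beta_s)=\rho^M_s$ for all $s<m$.
\end{enumerate}
\end{claim}
\begin{proof} Say that $Z\s X\cap M$ is \emph{dense below} an uncountable $A\s X$ from $M$ if it meets every uncountable subset of $A$ that lies in $M$. Call $Z$ \emph{positive} if it is dense below some such $A$. The nonpositive sets form an ideal containing the singletons.

Let $Z_0:=X\cap M$, and let $g_0$ be the identity. Suppose that $s<m$, that $Z_s$ is positive, and that $g_s:Z_s\rightarrow N\cap\omega_{m-s}$ is injective. Let $\lambda_s$ be least such that $Z_{s+1}:=\{\alpha\in Z_s\mid g_s(\alpha)<\lambda_s\}$ is positive. Then $\lambda_s$ is a limit ordinal. The countable set $g_s[Z_s]$ is bounded in $N\cap\omega_{m-s}$: for $s=0$ by a point of $X$, and for $s>0$ because $i=0$. Hence $\rho^M_s:=\min(N\setminus\lambda_s)$ is below $\omega_{m-s}$. Let $g_{s+1}:=e^{m-s}_{\rho^M_s}\circ(g_s\restriction Z_{s+1})$. Finally, pick $A_M$ such that $Z_m$ is dense below $A_M$.

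(1) As $g_m$ takes values in $\omega$, $Z_m\s N(\{\rho^M_s\mid s<m\})$. Let $\eta\in X\cap M$. Apply Corollary~\ref{generic} with $r:=m$ and a uniform ultrafilter on $A_M$ lying in $M$. At each of the $m$ choices, the set of good values is an uncountable subset of $A_M$ in $M$, so we can choose from $Z_m$. Thus $\eta\in N(Z_m)$.

(2) The set $Z_m\cap A$ is positive. By the minimality of $\lambda_s$, the set of $\alpha\in Z_m$ for which $F$ meets $[g_s(\alpha),\lambda_s)$ is not positive. Take $\beta_0\in Z_m\cap A$ outside these $m$ sets. Then $\beta_s=g_s(\beta_0)$, and $F$ misses $[\beta_s,\rho^M_s)$.
\end{proof}

By pressing down, there is $X'$ such that $A_M=X'$ for stationarily many models $M$. Fix a fan in $X'$. By recursion on $t<\omega_1$, choose a set $w_t$ and then a model $M_t$, as follows.

Let $w_t=\{p_m<\cdots<p_1\}$, with $p_1\in P$ and $p_j\in A_{j-2}$ for $j\ge2$. We require that $w_t$ lie above $X\cap M_u$ for all $u<t$, and that $N(w_t)$ contain $\Lambda$ and all the ordinals $\rho^{M_u}_s$, for $u<t$ and $s<m$. Such a set exists by Lemma~\ref{cover} and Corollary~\ref{generic}. Put $\beta^t:=\otp N(w_t)$. Let $M_t$ be a model with $\mathcal A\s M_t$ and $A_{M_t}=X'$, whose height exceeds $t$ and all $\beta^u$, $u\le t$. Put $\gamma^t:=\otp N(\{\rho^{M_t}_s\mid s<m\})$.

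By Claim~\ref{chain}(1), $\gamma^t$ is at least the height of $M_t$, and $\beta^t\ge\gamma^u$ for $u<t$. So both sequences tend to $\omega_1$, and $\gamma^u<\beta^t$ implies $u<t$. By Fact~\ref{moore}, for each $l$ there are only countably many $t$ such that $h(\gamma^u,\beta^t)\neq l$ for all $u<t$. So fix $t$, and $u_l<t$ for $l<L$, with $h(\gamma^{u_l},\beta^t)=l$.

Write $w:=w_t$ and $p:=\max(w)$. The ordinals $\nu_k(p)$ are distinct members of $N(w)$, so $K(w\cup\{\nu_k(p)\})$ tends to infinity with $k$. Fix $k\ge m$ such that $F:=F(w\cup\{\nu_k(p)\})$ contains all the $\rho_s^{M_{u_l}}$. Let $\alpha^l\in A_k(p)\cap M_{u_l}$ be given by Claim~\ref{chain}(2). Clause~(III) applies to $\{\alpha^l\}\cup w$: if $m=2$, then $b_p$ takes the same value at $\nu$ and $\nu'$, and if $m\ge3$, then $\nu>\nu'$. The color is $h(\gamma^{u_l},\beta^t)=l$. Take $I:=w$ and $J:=\{\alpha^l\mid l<L\}$.
\end{proof}

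\section{Coloring finite sets}\label{finite}

We now let $m$ vary. The symbols $b_\alpha$, $\Delta$ and $F$ refer to the value of $m$ under discussion. We say that an ordinal $\alpha$ \emph{extends} a node $r$ if $r\sq b_\alpha$.

\subsection{Perfect maps}
Let $\Gamma\s\omega_1$ be uncountable. A map $g$ from $\Gamma$ to nodes is \emph{perfect} if for every uncountable $\Gamma'\s\Gamma$ there is a node $r$ such that, for both $\epsilon<2$, $r^\smallfrown\epsilon\sq g(\gamma)$ for uncountably many $\gamma\in\Gamma'$.

Let $\mathcal P$ be a finite set of perfect maps on $\Gamma$. A \emph{split} is a sequence $\langle(r_g,\epsilon_g)\mid g\in\mathcal P\rangle$ for which the following sets, its \emph{near side} and \emph{far side}, are both uncountable:
$$\{\gamma\mid\forall g\ (r_g{}^\smallfrown\epsilon_g\sq g(\gamma))\},\qquad\{\gamma\mid\forall g\ (r_g{}^\smallfrown(1-\epsilon_g)\sq g(\gamma))\}.$$
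A sequence of splits \emph{approaches} $p\in\Gamma$ if $p$ is on the near side of each, and the nodes $r_g$ strictly increase along the sequence for every $g$.

\begin{lemma}\label{splits}
\begin{enumerate}
\item Every uncountable $\Gamma'\s\Gamma$ meets both sides of some split in uncountable sets.
\item There is a countable set of splits such that uncountably many $p\in\Gamma$ are approached by an infinite sequence from it.
\end{enumerate}
\end{lemma}
\begin{proof} (1) It suffices to shrink two uncountable sets $B,B'$ so that, for one given $g$, their images extend two incomparable nodes. Let $r$ witness perfectness for $B$. Some node $r'\not\sq r$ is extended by $g(\gamma)$ for uncountably many $\gamma\in B'$. It is incomparable with $r^\smallfrown0$ or with $r^\smallfrown1$.

(2) There are at most $\aleph_1$ splits; list them in type $\omega_1$, allowing repetitions. If (2) fails, then for every $t<\omega_1$ there is $p_t\in\Gamma\setminus t$ approached by a finite sequence of splits with indices below $t$ that has no proper end-extension of this kind. By Fodor's lemma, this sequence is the same for all $t$ in a stationary set $T$. Apply (1) to $\{p_t\mid t\in T\}$. The resulting split extends the sequence for uncountably many $t\in T$, a contradiction.
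\end{proof}

\subsection{The coloring}
\begin{defn} Let $z\s\omega_m$ be finite. A \emph{cluster} of $z$ is a nonempty set of the form $\{\alpha\in z\mid r\sq b_\alpha\}$. Any two clusters are nested or disjoint. A cluster $C$ with at least two points has \emph{level} $\min(\Delta[C]^2)$, at which it divides into two clusters, its \emph{halves}.

A \emph{packet} is a cluster $C$ that is the union of $m+1$ disjoint clusters of equal size, its \emph{pieces}, one of which is a half of $C$. This piece is the \emph{outer} one; if $m=1$, we choose the piece with the smaller maximum. Further:
\begin{itemize}
\item the \emph{joints} of $C$ are its subclusters containing at least two pieces;
\item the \emph{score} of $C$ is $|F(v)|$, where $v$ is the set of levels of its joints;
\item the \emph{color} of $C$ is $c_m(\{\max(Q)\mid Q\text{ is a piece}\})$;
\item the \emph{rank} of $C$ is the number of pieces whose maximum exceeds that of the outer piece.
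\end{itemize}
A packet is \emph{passive} if it has rank $0$, and \emph{active} if it has rank $1$. Let $\partial z\s\omega_{m-1}$ be the set of levels of those clusters that are not joints of a passive packet.
\end{defn}

\begin{defn} Let $d_0:=0$. For $m\ge1$ and finite $z\s\omega_m$, let
$$d_m(z):=t_m(z)+d_{m-1}(\partial z).$$
Here $t_m(z)$ is the color of the active packet of highest score, or $0$ if there is no active packet. Ties are broken by least minimum, and then by least size.
\end{defn}

Fix large regular cardinals $\chi_1<\chi_2<\cdots$ with $H_{\chi_m}\in H_{\chi_{m+1}}$, and with all the objects defined so far in $H_{\chi_1}$. The extra data $\mathcal P$ and $U$ in the next theorem are there to sustain the induction.

\begin{thm}\label{main} Let $m$ and $L$ be positive integers, and let $M\prec H_{\chi_m}$ be a model. Suppose that $M$ contains an uncountable $\Gamma\s\omega_1$, an injective sequence $\langle x_\gamma\mid\gamma\in\Gamma\rangle$ of finite subsets of $\omega_m$, and a finite set $\mathcal P$ of perfect maps on $\Gamma$. Let $U\s\omega_m$ be finite, not necessarily in $M$. Then there are disjoint finite $I,J\s\Gamma\cap M$ with $|I|=m$ such that:
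\begin{enumerate}
\item $J$ lies below $\max(I)$, and no point of $I$ lies between two points of $J$;
\item for $g\in\mathcal P$ and $\gamma\in J$, the values of $g$ on $I\cup\{\gamma\}$ are pairwise incomparable, and for $\iota\in I$, $\Delta(g(\gamma),g(\iota))$ does not depend on $\gamma$;
\item for every $u\s U$, $\{d_m(u\cup x_\gamma\cup\bigcup_{\iota\in I}x_\iota)\mid\gamma\in J\}$ is an interval of $L$ integers.
\end{enumerate}
\end{thm}
\begin{proof} We argue by induction on $m$. To \emph{shrink} means to replace $\Gamma$ by an uncountable subset lying in $M$. Shrinking to a $\Delta$-system and adding its root to $U$, we may assume that the sets $x_\gamma=\{f_j(\gamma)\mid j<k\}$ are pairwise disjoint, have size $k>0$, and miss $U$. We may also assume that each $f_j$ is increasing, that the truth of $f_j(\gamma)<f_{j'}(\gamma')$ depends only on $j$, $j'$ and the order of $\gamma$ and $\gamma'$, and that the position of $f_j(\gamma)$ relative to $U$ is the same for all $\gamma\in\Gamma\cap M$.

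For $\sigma\s k$, a \emph{$\sigma$-point} is an ordinal $f_j(\gamma)$ with $j\in\sigma$.

\begin{claim}\label{normal} After shrinking, $k$ can be partitioned into \emph{classes} $\sigma$, each with a node $r_\sigma$ extended by all $\sigma$-points, and each of one of the following two kinds.
\begin{itemize}
\item \emph{Perfect:} the map $g_\sigma$ that sends $\gamma$ to the longest common initial segment of the branches $b_{f_j(\gamma)}$, $j\in\sigma$, is perfect.
\item \emph{Convergent:} there is a node $b^\sigma$ such that $\lambda_j(\gamma):=\Delta(b_{f_j(\gamma)},b^\sigma)$ is defined for $j\in\sigma$, and $\lambda_j(\gamma)<\lambda_{j'}(\gamma')$ whenever $j,j'\in\sigma$ and $\gamma<\gamma'$.
\end{itemize}
Moreover, if a point of $U$ or a point of another class extends $r_\sigma$, then $\sigma$ is convergent, and the point extends $b^\sigma\restriction(\lambda_j(\gamma)+1)$ for all $j\in\sigma$ and $\gamma\in\Gamma\cap M$.
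\end{claim}
\begin{proof} Suppose that $\gamma\mapsto b_{f_j(\gamma)}$ is not perfect, and shrink to a witness. The nodes extended by uncountably many $f_j(\gamma)$ then form a chain, with union $b$, say. Only countably many of these points extend $b$, and only countably many leave $b$ at any given place. So we may shrink to make $\Delta(b_{f_j(\gamma)},b)$ strictly increasing, and cut $b$ down to the supremum of these ordinals. Do this for every such $j$.

Let $j\sim j'$ if, for every node $r$, the sets $\{\gamma\mid r\sq b_{f_j(\gamma)}\}$ and $\{\gamma\mid r\sq b_{f_{j'}(\gamma)}\}$ have countable symmetric difference. Shrinking can only enlarge this equivalence relation, so shrink until it no longer changes. Its classes will be ours. If some coordinate in $\sigma$ is perfect, then so is $g_\sigma$. Otherwise, all coordinates in $\sigma$ have the same node $b$, and one more shrinking makes $\sigma$ convergent.

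Start with $r_\sigma:=\emptyset$; we shall lengthen these nodes finitely often. For two distinct classes, we may shrink so that some node $s$ is extended by all points of one of them, say $\sigma'$, and by no point of the other, $\sigma$. Lengthen $r_{\sigma'}$ so that it extends $s$. It remains to deal with a class $\sigma$ and a node $s$ that no $\sigma$-point extends, where $s$ is either as above or equal to $b_\upsilon$ for some $\upsilon\in U$.

$\br$ If $\sigma$ is perfect, pick in $M$ a node $r$ witnessing perfectness. One of $r^\smallfrown0$ and $r^\smallfrown1$ is incomparable with $s$. Shrink, and lengthen $r_\sigma$ to extend it.

$\br$ If $\sigma$ is convergent and $s$ differs from $b^\sigma$ at a place $\le\lambda_j(\gamma)$ for some $j\in\sigma$ and $\gamma\in\Gamma\cap M$, pass to a final segment of $\Gamma$ and lengthen $r_\sigma$ beyond $\lambda_j(\gamma)$. If there is no such place, then $s$ extends all the nodes $b^\sigma\restriction(\lambda_j(\gamma)+1)$, as the claim allows.
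\end{proof}

Shrink further so that the order relations among the ordinals $\lambda_j(\gamma)$ and $\Delta(f_j(\gamma),f_{j'}(\gamma))$, for a single $\gamma$, do not depend on $\gamma$. Arrange also that the score and color of a packet of $x_\gamma$ depend only on its set of coordinates.

A \emph{bush} of $\gamma$ is a set $\{f_j(\gamma)\mid j\in\sigma\}$ for a perfect class $\sigma$, or a nonempty set $\{f_j(\gamma)\mid j\in\sigma,\ \lambda_j(\gamma)=\lambda\}$ for a convergent class $\sigma$ and an ordinal $\lambda$. Let
$$x^*_\gamma:=\{\lambda_j(\gamma)\mid j\text{ is in a convergent class}\}\cup\bigcup\{\partial D\mid D\text{ is a bush of }\gamma\}.$$
Let $V$ be the finite set of all $\Delta(r,r')$, for incomparable $r,r'$ among the nodes $r_\sigma$ and the branches $b_\upsilon$, $\upsilon\in U$. Let $\mathcal P'$ consist of the restrictions of the maps in $\mathcal P$, together with the maps $g_\sigma$.

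In each of the two cases below, we shall find $I$ and $J$ satisfying (1), satisfying (2) with $\mathcal P'$ in place of $\mathcal P$, and with the following property. For $u\s U$ and $\gamma\in J$, put
$$z_\gamma:=u\cup\bigcup\{x_\iota\mid\iota\in I\cup\{\gamma\}\},$$
and let $Z_\sigma$ be the cluster of points of $z_\gamma$ that extend $r_\sigma$. The property is:
\begin{equation}\label{half}
\text{for every class }\sigma,\text{ some bush of class }\sigma\text{ is a half of }Z_\sigma.
\end{equation}
For a convergent class this is automatic. We first describe $z_\gamma$ for any such $I$ and $J$.

By Claim~\ref{normal}, the bushes are clusters of $z_\gamma$. A subcluster of $Z_\sigma$ that has at least two points and contains a $\sigma$-point is of one of three types:
\begin{enumerate}
\item[(B)] it is contained in a bush of some index $\iota$;
\item[(C)] $\sigma$ is convergent, one half is a bush of some index $\iota$, the level is $\lambda_j(\iota)$ for some $j\in\sigma$, and the other half contains all $\sigma$-points of all later indices in $I\cup\{\gamma\}$;
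\item[(P)] $\sigma$ is perfect, and the cluster is a union of at least two bushes.
\end{enumerate}
Clusters of type (B) or (C) are said to \emph{belong} to $\iota$. Any cluster with at least two points that is of none of these types is \emph{rigid}; its level is in $V$.

For $\gamma,\gamma'\in J$, replacing each $f_j(\gamma)$ by $f_j(\gamma')$ gives a bijection $z_\gamma\rightarrow z_{\gamma'}$. By (1), (2) and our shrinking, it preserves the order of ordinals and maps clusters onto clusters of the same type. So it preserves packets, joints and ranks. It also preserves the level of every cluster that does not belong to $\gamma$. We call it the \emph{replacement map}.

\begin{claim}\label{packets} Suppose that a packet $C$ of $z_\gamma$ contains a $\sigma$-point. Then one of the following holds:
\begin{enumerate}
\item[(a)] $Z_\sigma$ is contained in one piece of $C$;
\item[(b)] $C$ is contained in a bush;
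\item[(c)] $\sigma$ is perfect, $C=Z_\sigma$, and the pieces are the bushes;
\item[(d)] $C$ is of type \textup{(C)} for $\sigma$ and some $\iota$, and its rank is at least the number of indices in $I\cup\{\gamma\}$ above $\iota$.
\end{enumerate}
\end{claim}
\begin{proof} Note that $|Z_\sigma|\ge(m+1)|\sigma|$. Suppose that $Z_\sigma\subsetneq C$ and (a) fails. Then $Z_\sigma$ is a union of at most $m$ pieces, and each of its halves is a union of pieces. By \eqref{half}, the pieces have size at most $|\sigma|$, which is impossible. So we may assume that $C\s Z_\sigma$, and that $C$ is not of type (B).

$\br$ If $C$ is of type (P), then its outer piece is a union of bushes. So the pieces have size at least $|\sigma|$, and (c) follows.

$\br$ Suppose that $C$ is of type (C), with bush $D$ of $\iota$, and that there is a later index. Here $m\ge2$, since there are no convergent classes when $m=1$. The other half has at least $|\sigma|\ge|D|$ points, so $D$ is the outer piece. Write $\max(D)=f_j(\iota)$. The points $f_j(\iota')$, for $\iota'>\iota$, are in $C$ and exceed $\max(D)$. They lie in distinct pieces, as a cluster containing two of them has more than $|\sigma|$ points. So (d) holds.
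\end{proof}

Note that (a) fails if some joint of $C$ is of type (B), (C) or (P) for $\sigma$. We now divide into two cases.

\medskip
\underline{\textbf{Case 1: $m\ge2$ and $\{x^*_\gamma\mid\gamma\in\Gamma\}$ is uncountable.}} Shrink so that $\gamma\mapsto x^*_\gamma$ is injective. Pick in $M$ a split for $\mathcal P'$, with sides $B$ and $B'$. Pick a model $M'\prec H_{\chi_{m-1}}$ in $M$ that contains $B'$, $\langle x^*_\gamma\mid\gamma\in B'\rangle$ and $\mathcal P'$. Pick $\gamma^*\in B\cap M$ above the height of $M'$, and let
$$U^*:=V\cup\Delta[x_{\gamma^*}]^2\cup\{\lambda_j(\gamma^*)\mid j\text{ is in a convergent class}\}.$$
Apply the induction hypothesis to $M'$, $\langle x^*_\gamma\mid\gamma\in B'\rangle$, the restrictions of the maps in $\mathcal P'$, and $U^*$. We get $I'$ and $J$; put $I:=I'\cup\{\gamma^*\}$. Then (1) and (2) hold. For every perfect $\sigma$, the bush of $\gamma^*$ is a half of $Z_\sigma$. So \eqref{half} holds, and $Z_\sigma$ is a passive packet. Fix $u\s U$.

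\begin{claim} There is $u^*\s U^*$ such that $\partial z_\gamma=u^*\cup\bigcup\{x^*_\iota\mid\iota\in I'\cup\{\gamma\}\}$ for all $\gamma\in J$.
\end{claim}
\begin{proof} Every cluster of type (P) is a joint of a passive packet $Z_\sigma$, so it contributes nothing. Suppose that a cluster belonging to some $\iota\neq\gamma^*$ is a joint of a passive packet. Alternatives (a), (c) and (d) of Claim~\ref{packets} are impossible, so the packet lies in a bush of $\iota$. Hence the clusters belonging to $\iota$ contribute exactly $x^*_\iota$. The remaining clusters are rigid or belong to $\gamma^*$. They contribute a subset of $U^*$, which by the replacement map does not depend on $\gamma$.
\end{proof}

\begin{claim} $t_m(z_\gamma)$ does not depend on $\gamma\in J$.
\end{claim}
\begin{proof} It suffices to show that the replacement map preserves the score and color of each active packet $C$. If $C$ lies in a bush of $\gamma$, this was arranged by shrinking. Otherwise, suppose that $C$ contains a $\sigma$-point of $\gamma$. Alternative (c) of Claim~\ref{packets} would make $C$ passive. Alternative (d) would give it rank at least $2$, because $\gamma<\max(I')<\gamma^*$. So $Z_\sigma$ lies in one piece. It follows that no joint of $C$ belongs to $\gamma$. As $f_j(\gamma)<f_j(\gamma^*)$, it also follows that no piece has its maximum in $x_\gamma$. So the levels of the joints and the maxima of the pieces are unchanged.
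\end{proof}

By these two claims and the induction hypothesis, (3) holds.

\medskip
\underline{\textbf{Case 2: otherwise.}} Shrink so that $x^*_\gamma$ is constant; this is possible for $m=1$ as well, since then $x_\gamma^*\s\omega$. All classes are now perfect. Fix $R<\omega$ that bounds $|F(V)|$ and the scores of the packets of the sets $x_\gamma$. For a class $\sigma$, let $f_\sigma(\gamma):=\max\{f_j(\gamma)\mid j\in\sigma\}$. Shrink so that each set $f_\sigma[\Gamma]$ has the property of $X'$ in Theorem~\ref{core}. This property passes to uncountable subsets.

Work in $M$. By Lemma~\ref{splits}(2), fix a countable set of splits for $\mathcal P'$ and, for uncountably many $p\in\Gamma$, a sequence $\langle(r^k_g,\epsilon^k_g)\mid g\in\mathcal P'\rangle$, $k<\omega$, from this set that approaches $p$. Thin out each sequence so that $\epsilon^k_g$ does not depend on $k$. For $k_1<\cdots<k_m$, the \emph{score of $\sigma$} is
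$$\bigl|F(\{\dom(r^{k_1}_{g_\sigma}),\ldots,\dom(r^{k_m}_{g_\sigma})\})\bigr|.$$
The \emph{winner} is the class of highest score, ties being broken by the least point in $x_p$. By Ramsey's theorem and Corollary~\ref{score}, we may thin out again so that the winner is the same for all $k_1<\cdots<k_m$, and always has score above $R$. For uncountably many $p$, the winner $\sigma^*$, the bits $\epsilon_g^k$ and the first $m$ splits are the same.

The images under $f_{\sigma^*}$ of these $p$ and of the far sides of their splits form a fan in $f_{\sigma^*}[\Gamma]$. Theorem~\ref{core} provides a configuration in it, and we let $(I,J)$ be its preimage. Then (1) holds, and so does (2) for $\mathcal P'$. For every class $\sigma$, the bush of the index on the far side of the $k_1^{\text{th}}$ split is a half of $Z_\sigma$, and this index is the second largest in $I\cup\{\gamma\}$. So \eqref{half} holds, and $Z_\sigma$ is an active packet whose score is the score of $\sigma$.

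Fix $u\s U$. By Claim~\ref{packets}, every other packet of $z_\gamma$ either lies in a bush or has only rigid joints, so its score is at most $R$. Therefore $t_m(z_\gamma)$ is the color of $Z_{\sigma^*}$, namely $c_m(f_{\sigma^*}[I\cup\{\gamma\}])$. As $\gamma$ ranges over $J$, this runs through an interval of $L$ integers.

It remains to see that $\partial z_\gamma$ does not depend on $\gamma\in J$. By Claim~\ref{packets}, the clusters belonging to $\gamma$ contribute exactly $x^*_\gamma$, which is constant. The contribution of the other clusters is preserved by the replacement map. So (3) holds.
\end{proof}

\section{Connecting the dots}\label{dots}

\begin{proof}[Proof of Theorem~A$'$] Let $d(z)$ be the exponent of $2$ in $d_n(z)+1$. Given $\mathcal X$ and $k$, apply Theorem~\ref{main} to $\aleph_1$ distinct members of $\mathcal X$, with $m:=n$, $L:=2^{k+1}$ and $\mathcal P=U=\emptyset$. Among any $2^{k+1}$ consecutive positive integers, one is an odd multiple of $2^k$.
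\end{proof}

\begin{proof}[Proof of Theorem~A] The divisible hull of $G$ is a direct sum of countable groups, so we may assume that $G\s\bigoplus_{\alpha<\omega_n}G_\alpha$ with each $G_\alpha$ countable. Put $c(x):=d(\supp(x))$, for $d$ as in Theorem~A$'$.

Let $X\s G$ be uncountable. We may assume that the supports of its elements form a $\Delta$-system with root $r$, that all its elements have the same restriction $g$ to $r$, and that none of them is supported in $r$. Let $r':=\supp((n+1)g)$, and put $y_x:=r'\cup(\supp(x)\setminus r)$ for $x\in X$. The sets $y_x$ are distinct, and for distinct $x_0,\ldots,x_n\in X$,
$$\supp(x_0+\cdots+x_n)=y_{x_0}\cup\cdots\cup y_{x_n}.$$
Now apply Theorem~A$'$ to $\{y_x\mid x\in X\}$.
\end{proof}

\begin{proof}[Proof of Theorem~B] Restrict the map $d$ of Theorem~A$'$ to $[\omega_n]^{n+1}$, and consider families of singletons.
\end{proof}

\begin{proof}[Proof of Theorem~C] If $|G|<\aleph_n$, then $n\ge2$ and Theorem~A applies. Suppose that $|G|\ge\aleph_n$ and $c:G\rightarrow\omega$. Under $\gch$, $\aleph_n=\beth_{n-1}^+$, and the Erd\H{o}s--Rado theorem \cite{ER} gives $\beth_{n-1}^+\rightarrow(\omega_1)^n_\omega$. Applying it to $\{x_1,\ldots,x_n\}\mapsto c(x_1+\cdots+x_n)$ yields an uncountable $X\s G$ such that $c$ is constant on $\fs_n(X)$.
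\end{proof}

\end{document}
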